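\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\para}[1]{\par\bigskip\refstepcounter{subsection}%
  \noindent{\bf(\thesubsection)}\ {\em #1}\ }
\newenvironment{stmt}[1]{\par\bigskip\refstepcounter{subsection}%
  \noindent{\bf(\thesubsection)}\ {\sc #1.}\ \itshape}{\par\medskip}
\newenvironment{theo}{\par\medskip\noindent{\sc Theorem.}\ \itshape}{\par\medskip}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\ul}{\underline}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
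\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The Verlinde formula for parabolic $G$-bundles\\ and the torsion primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be simple and simply connected. In characteristic zero, the sections
of a dominant line bundle on the stack of quasi-parabolic $G$-bundles on a curve
are counted by the Verlinde formula, and the higher cohomology vanishes. We show
that the Verlinde number is a lower bound in every characteristic, and we
disprove the characteristic-free form of both statements. If the characteristic
is any torsion prime of $G$, the formula fails on every smooth curve of genus $g$
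with $n\geq1$ marked points and $2g-2+n>0$. The extra sections are explicit. For
fusion with the adjoint representation we find the corrected formula in all
characteristics; a correction occurs exactly at the torsion primes. At these
primes, on every unmarked curve of genus at least two, the powers of the theta
bundle have cohomology in arbitrarily high degree.
\end{abstract}

\section{Introduction.}

\para{}\label{th:ineq}
Let $k$ be an algebraically closed field of characteristic $p\geq0$, let $G$ be a
simple, simply connected group of rank $r$ with highest root $\theta$, and let $X$ be a
smooth connected projective curve of genus $g$ over $k$ with distinct points
$x_1,\dots,x_n$. Choose a level $\ell\geq0$ and dominant weights
$\lambda_1,\dots,\lambda_n$ with $\pair{\lambda_j}{\theta^\vee}\leq\ell$. As in
\cite{LS}, these data determine a stack $\Bun_G^{par}$ of quasi-parabolic
$G$-bundles and a line bundle $\cL(\ell,\ul\lambda)$ on it. Put
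$$h^i(\ell,\ul\lambda)=\dim_kH^i(\Bun_G^{par},\cL(\ell,\ul\lambda)).$$
Let $v_g(\ell,\ul\lambda)$ be the Verlinde number, that is, the dimension of the
corresponding space of conformal blocks over $\C$.

For $k=\C$, Laszlo and Sorger \cite{LS} computed $\Pic(\Bun_G^{par})$ and
identified the sections with conformal blocks, so that $h^0=v_g$. Their statement
covers the classical groups and $G_2$; for the other groups see \cite{So},
\cite{Te}. Teleman \cite{Te} also proved that $h^i=0$ for $i>0$. Faltings \cite{F2}
then showed that the Picard group is the same in every characteristic. The
natural final form of the theorem would say that the numbers $h^i$ are also the
same in every characteristic. We shall see that this is false. The following
part of it holds in general.

\begin{theo}
In every characteristic $h^0(\ell,\ul\lambda)\geq v_g(\ell,\ul\lambda)$, with
equality if $h^1(\ell,\ul\lambda)=0$.
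\end{theo}

The closest earlier results point towards equality. Mehta and Ramadas \cite{MR}
proved that moduli spaces of parabolic bundles of rank two on a generic curve are
Frobenius split for $p\geq5$. Sun and Zhou \cite{SZ} proved, in any rank, global
$F$-regularity of the reductions modulo almost all primes. Level one for simply
laced groups is studied by Faltings in \cite{F3}. We know of no earlier
counterexample.

\para{}\label{th:main}
Write $\theta^\vee=\sum_{j=1}^ra_j\alpha_j^\vee$ in terms of the simple coroots and
put $a_0=1$. Let $d$ be the least common multiple of the $a_j$:
$$\begin{array}{c|c|c|c|c|c}
G&A_r,\ C_r&B_r\ (r\geq3),\ D_r\ (r\geq4),\ G_2&F_4,\ E_6&E_7&E_8\\\hline
d&1&2&6&12&60
\end{array}$$
This is also the minimal Dynkin index tabulated in \cite[\S2]{LS}. The prime
divisors of $d$ are the {\em torsion primes} of $G$ \cite{St}. Our main result is
the following.

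\begin{theo}
Suppose that $p$ is a torsion prime of $G$, and let $(X,x_1,\dots,x_n)$ be any
pointed curve with $n\geq1$. The equality
$h^0(\ell,\ul\lambda)=v_g(\ell,\ul\lambda)$ holds for all $(\ell,\ul\lambda)$ if and
only if $g=0$ and $n\leq2$. In every other case there is an explicit
$(\ell,\ul\lambda)$, depending only on $G,p,g,n$, such that
$$h^0(\ell,\ul\lambda)>v_g(\ell,\ul\lambda)\qquad\text{and}\qquad
h^1(\ell,\ul\lambda)\neq0.$$
\end{theo}

Thus the failure is not confined to special curves, and it occurs for every $G$
other than $SL_{r+1}$ and $Sp_{2r}$. The next two theorems make it precise.

\para{}\label{th:line}
In genus zero we have an exact formula. For a weight $\lambda$ as above, let
$\lambda^*$ be the dual weight and put
$$\Lambda_0=\ell-\pair{\lambda}{\theta^\vee},\qquad
\Lambda_j=\pair{\lambda}{\alpha_j^\vee}\quad(1\leq j\leq r),\qquad
J=\{j:\Lambda_j\neq0\}.$$

\begin{theo}
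Let $X=\PP^1$, $n=3$ and $\ell\geq2$. In every characteristic,
$$h^0(\ell,(\lambda,\lambda^*,\theta))=
\begin{cases}|J|&\text{if $a_j=0$ in $k$ for all $j\in J$,}\\
|J|-1&\text{otherwise.}\end{cases}$$
In particular these numbers all agree with the Verlinde numbers if and only if
$p$ is not a torsion prime of $G$.
\end{theo}

The value $|J|-1$ in characteristic zero is the known adjoint fusion rule
\cite{UW}. Each torsion prime is itself one of the $a_j$, so the Verlinde formula
fails at every positive level divisible by $p$. For example, if $p=2$ and $G$ is not of
type $A$ or $C$, then $\cL(2,(\theta,\theta,\theta))$ has a nonzero section although
its Verlinde number is $0$.

\para{}\label{th:genus}
In positive genus one marked point is enough, and the excess is unbounded as the
genus and the level grow.

\begin{theo}
Suppose that $p$ is a torsion prime of $G$, that $g\geq1$ and that $n=1$. Then for
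every pointed curve $(X,x)$ and every $m\geq1$,
$$h^0(md,\theta)\ \geq\ v_g(md,\theta)+\min\Bigl(m,\frac{p^g-1}{p-1}\Bigr).$$
\end{theo}

The extra sections come from the constant term of the Szeg\H o kernel. It is
classical that this term is a connection, and that it is the logarithmic
derivative of a determinantal theta function (see \cite{F1}, \cite{BB}). When $p$
divides the Dynkin index, its trace against $\g$ becomes a tensor. We evaluate this
tensor at a bundle induced from a torsion line bundle. The value is governed by
the logarithmic differential form that Cartier and Serre \cite{Se} attach to a
$p$-torsion line bundle. Every section coming from characteristic zero vanishes
at such a bundle.

\para{}\label{th:high}
Without marked points the vanishing theorem fails in a strong way. Let $\cL$ be
the generator of level one of $\Pic(\Bun_G)$, and let $e$ be the Dynkin index of a
faithful representation of $G$.

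\begin{theo}
Suppose that $p$ is a torsion prime of $G$, and let $X$ be any curve of genus
$g\geq2$. There are infinitely many $i$ such that $H^i(\Bun_G,\cL^{me})\neq0$ for all
sufficiently large $m$.
\end{theo}

Together with (\ref{th:main}), this shows that at a torsion prime Teleman's
theorem fails on every pointed curve with $2g-2+n>0$. The cause is a bundle
whose automorphism group has a number of components divisible by $p$. Such
disconnected centralizers go back to Borel and Steinberg (see \cite{St}). We pass
from them to cohomology by the finite generation theorem of Touz\'e and van der
Kallen \cite{TK}.

\para{}
Two questions are not settled here. If $p$ is not a torsion prime, we prove the
Verlinde formula only in the genus zero cases of Section \ref{sec:line}. If $p$ is
a torsion prime and $n=0$, we do not decide whether $h^0$ is the Verlinde number.

\section{Vertices of the alcove.}

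In this section $G$ is the Chevalley group over $\Z$.

\para{Notation.}\label{notation}
Let $T\subset B$ be a maximal torus and a Borel subgroup, $\ft\subset\g$ the Lie
algebras of $T$ and $G$, $\Phi$ the root system, $W$ the Weyl group, and $u_\alpha$
the root homomorphisms. The character lattice of $T$ is the weight lattice $P$,
with basis $\varpi_1,\dots,\varpi_r$. The cocharacter lattice is the coroot lattice
$Q^\vee$. Put $\alpha_0=-\theta$, so that $\sum_{j=0}^ra_j\alpha_j^\vee=0$. Since
$a_0=1$, the map $\varphi\mapsto(\varphi(\alpha_j^\vee))_j$ is an isomorphism
\begin{equation}\label{eq:tstar}
\ft_k^*=P\otimes k\ \simeq\ \Bigl\{(c_0,\dots,c_r)\in k^{r+1}:\sum a_jc_j=0\Bigr\}.
\end{equation}

The $G$-module $\g$ is generated by a highest root vector, so it is the Weyl
module of highest weight $\theta$. By Kempf's vanishing theorem \cite[II.4]{J},
labeling a point $x$ by $\theta$ has the same effect on cohomology as tensoring
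with the vector bundle $\ad_x^*$ whose fiber at $E$ is $E(\g)_x^*$. For the same
reason, cohomology is unchanged if we replace the parabolic subgroups by $B$, or
add points labeled by $0$.

\para{The trace form.}\label{trace}
Normalize the invariant form on $\g_\Q$ by $(\theta^\vee,\theta^\vee)=2$. It is
integral on $\g_\Z$: it is integral on $Q^\vee$, and in a Chevalley basis
$(X_\alpha,X_{-\alpha})=(\alpha^\vee,\alpha^\vee)/2\in\{1,2,3\}$. The Dynkin index
$d_V$ of a representation $V$ over $\Z$ is defined by $\tr_V(ab)=d_V\,(a,b)$. Hence
{\em if $p$ divides $d_V$, then $\tr_V(ab)=0$ for all $a,b\in\g_k$}. By
\cite[\S2]{LS} there is a $V$ with $d_V=d$.

\para{}\label{vertex}
Fix $i\in\{1,\dots,r\}$. Let $\nu\in Q^\vee\otimes\Q$ be the vertex of the
fundamental alcove with $\pair{\theta}{\nu}=1$ and $\pair{\alpha_j}{\nu}=0$ for
$j\neq0,i$. Then $(\nu,\theta^\vee)=1$, and so
\begin{equation}\label{eq:nu}
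(\nu,\alpha_j^\vee)=\delta_{ij}/a_i\qquad(1\leq j\leq r).
\end{equation}
In particular $\pair{\alpha_i}{\nu}$ is $1/a_i$, $1/(2a_i)$ or $1/(3a_i)$. The root
system $\Phi'=\{\alpha\in\Phi:\pair{\alpha}{\nu}\in\Z\}$ has the basis
$\{\alpha_j:0\leq j\leq r,\ j\neq i\}$. It has rank $r$, so its Weyl group $W'$ has
no nonzero invariants in $P\otimes\Q$. Also $w\nu-\nu\in Q^\vee$ for $w\in W'$.

\begin{stmt}{Lemma}\label{lem:sums}
Let $n_\chi$ be the multiplicity of the weight $\chi$ in $V$. Divide the weights
into classes according to the value of $\pair{\chi}{\nu}$ modulo $\Z$. Then
$$\sum_{\chi\in\Sigma}n_\chi\,\chi=0\quad\text{for each class $\Sigma$, and}\qquad
\sum_\chi n_\chi\pair{\chi}{\nu}\,\chi=\frac{d_V}{a_i}\,\varpi_i.$$
\end{stmt}

\begin{proof}
The first sum is $W'$-invariant. The value of the second on $\alpha_j^\vee$ is
$\tr_V(\nu\,\alpha_j^\vee)=d_V(\nu,\alpha_j^\vee)$, and we apply (\ref{eq:nu}).
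\end{proof}

\begin{stmt}{Lemma}\label{lem:pair}
Suppose that the prime $p$ divides $a_i$. There is a point
$\nu'\in Q^\vee\otimes\Q$ such that no root is integral on both $\nu$ and $\nu'$,
and such that some element of order $p$ of $W$ fixes both $\nu$ and $\nu'$ modulo
$Q^\vee$.
\end{stmt}

\begin{proof}
The coroot lattice $Q'$ of $\Phi'$ satisfies $Q^\vee/Q'\simeq\Z/a_i\Z$. The group
$W'\ltimes Q^\vee$ permutes the alcoves of $\Phi'$, and its normal subgroup
$W'\ltimes Q'$ does so simply transitively. So the stabilizer of an alcove is
cyclic of order $a_i$. It fixes the barycenter $\nu'$ of that alcove, on which no
root of $\Phi'$ is integral. Take the linear part of an element of order $p$ of
this stabilizer.
\end{proof}

\section{Specialization.}

In this section $R$ is a complete discrete valuation ring with residue field $k$
and fraction field $K$, and $\cX$ is a smooth pointed curve over $R$ with special
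fiber $X$.

\para{}\label{facts}
The stack $\cB$ of quasi-parabolic $G$-bundles on $\cX$ is smooth over $R$, with
geometrically irreducible fibers. We use the following known facts.

\smallskip
$(a)$ There is a line bundle $\cL$ of level one on $\Bun_G$ over $R$, which generates
the Picard group of each geometric fiber \cite{F2}. Hence $\cL(\ell,\ul\lambda)$ is
defined on $\cB$. For a line bundle $\xi$ on $X$, the line bundle with fibers
$\det R\Gamma(X,E(V)\otimes\xi)^{-1}$ is isomorphic to $\cL^{d_V}$. This is proved
in \cite{LS} in characteristic zero, and follows in general by lifting.

$(b)$ Choose a further section $x_0$, disjoint from the marked ones. Let $\cQ$ be the
product of the affine Grassmannian at $x_0$ with the flag varieties of the marked
points. It is an increasing union of flat projective $R$-schemes \cite{F2}. The map
$\cQ\to\cB$ is an \'etale locally trivial torsor under the group of maps
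$\cX-x_0\to G$ (\cite{DS}, \cite{LS}).

$(c)$ Over a field, $\Bun_G$ has quasi-compact open substacks whose complements
have arbitrarily large codimension \cite[\S3]{BD}. As the stack is smooth, the
cohomology of a vector bundle in a given degree can be computed on such an open
substack. In particular it commutes with extension of the ground field. So the
equality $h^0=v_g$, known over $\C$, holds over every field of characteristic zero.

\begin{stmt}{Lemma}\label{lem:spec}
The sections of $\cL(\ell,\ul\lambda)$ on $\cB_k$ which extend to $\cB$ form a
subspace of dimension $\dim_KH^0(\cB_K,\cL(\ell,\ul\lambda))$.
\end{stmt}

Dimensions are taken in $\mathbb N\cup\{\infty\}$; we shall not need their
finiteness in characteristic $p$.

\begin{proof}
The stack $\cB$ is regular and irreducible, and $\cB_k$ is a prime divisor cut out
by a uniformizer. The order of vanishing along $\cB_k$ defines a norm on each
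finite-dimensional subspace $F\subset H^0(\cB_K,\cL(\ell,\ul\lambda))$. The unit
ball consists of the sections in $F$ that extend to $\cB$. It is a lattice in $F$,
because $K$ is complete, and its reduction injects into the sections on $\cB_k$.
Now take the union over $F$.
\end{proof}

\para{Proof of Theorem \ref{th:ineq}.}
We may assume $p>0$. Lift the pointed curve to the ring $R$ of Witt vectors of
$k$. Lemma \ref{lem:spec} gives $h^0\geq v_g$.

Suppose $h^1=0$ and write $L=\cL(\ell,\ul\lambda)$. Each section of $L$ on $\cB_k$
then lifts compatibly to all the $\cB\otimes R/p^m$. Pull these lifts back to the
flat projective schemes $Z$ that exhaust $\cQ$. By the theorem on formal functions
they define a section $\psi$ of $L$ on $\cQ$.

For $f\in A=\cO(\cX-x_0)$ and $\alpha\in\Phi$, the section $\psi$ is invariant under
the one-parameter group $t\mapsto u_\alpha(tf)$. Indeed, on each $Z$ this is an
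identity in the free module $H^0(Z,L)[t]$, and it holds modulo every $p^m$. The
elements $X_\alpha\otimes f$ generate the Lie algebra $\g\otimes A_K$, which
therefore annihilates $\psi_K$. So $\psi_K$ is a conformal block, by the Borel--Weil
description of $H^0(\cQ_K,L)$ used in \cite{LS}.

Linearly independent sections on $\cB_k$ stay independent on $\cQ_k$. By flatness,
the corresponding $\psi_K$ are then independent over $K$. Hence $h^0\leq v_g$.
\hfill$\square$

\section{The projective line.}\label{sec:line}

In this section $X=\PP^1$, with coordinate $z$, and $p$ is arbitrary.

\para{}\label{birkhoff}
Let $\cB_2$ be the stack of $G$-bundles with Borel reductions at $0$ and $\infty$.
It is the quotient of the affine flag variety at $0$ by the group
$$I^-=\{\gamma\in G(k[z^{-1}]):\gamma(\infty)\in B^-\},$$
where $B^-$ is the opposite Borel subgroup. By the Birkhoff decomposition (see
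\cite{F2}), its points are indexed by the affine Weyl group, and the codimension
of a point is the length of its index. So the base point $o$ gives an open
substack $BT$, whose complement has $r+1$ components $D_0,\dots,D_r$, all of
codimension one.

Put $y_j(t)=u_{-\alpha_j}(t)$ for $j\geq1$ and $y_0(t)=u_\theta(tz^{-1})$. These lie
in $I^-$. The closure $C_j$ of $t\mapsto y_j(t)\,o$ is a projective line in the
flag variety, and its point $t=\infty$ maps to the generic point of $D_j$.

Label $0$ by $\lambda$ and $\infty$ by $\mu$. The line bundle
$\cL(\ell,(\lambda,\mu))$ has degree $\Lambda_j$ on $C_j$. The torus $T$ acts
trivially on its fiber at $o$ if and only if $\mu=\lambda^*$. Restriction to $BT$
gives
$$h^0(\ell,(\lambda,\mu))\leq\delta_{\mu,\lambda^*}=v_0(\ell,(\lambda,\mu)).$$
With Theorem \ref{th:ineq}, this proves {\em the Verlinde formula for $g=0$ and
$n\leq2$ in every characteristic}.

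\para{Proof of Theorem \ref{th:line}.}
We may take the three points to be $0,\infty,1$. Put
$L=\cL(\ell,(\lambda,\lambda^*))$. By (\ref{notation}) we must count the sections of
$L\otimes\ad_1^*$ on $\cB_2$.

Let $\epsilon$ span the fiber of $L$ at $o$. The sections on $BT$ are the
$\epsilon\otimes\varphi$, where $\varphi\in(\g^*)^T=\ft^*$ is a linear form vanishing
on the root spaces. As $\cB_2$ is smooth, such a section extends if and only if it
has no pole along any $D_j$. This can be tested on $C_j$, which passes through the
generic point of $D_j$.

The value of $y_j(t)$ at $z=1$ is $u_{-\alpha_j}(t)$. By invariance under $I^-$, the
restriction of our section to $C_j-\{\infty\}$ is
$$y_j(t)\epsilon\otimes\Ad^*(u_{-\alpha_j}(t))\varphi
=y_j(t)\epsilon\otimes\bigl(\varphi\pm t\,\varphi(\alpha_j^\vee)\,X_{\alpha_j}^*\bigr),$$
where $X_\alpha^*\in\g^*$ is the coordinate of $X_\alpha$. The first factor is a
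nowhere vanishing section of $L$ on the affine line, so it has order $\Lambda_j$
at $\infty$. The product is thus regular if and only if $\Lambda_j>0$ or
$\varphi(\alpha_j^\vee)=0$. By (\ref{eq:tstar}),
$$H^0(\cB_2,L\otimes\ad_1^*)\simeq\Bigl\{(c_j)\in k^J:\sum_{j\in J}a_jc_j=0\Bigr\}.$$
This gives the formula. Taking $k=\C$ shows that the Verlinde number is $|J|-1$,
so the two agree if $p$ divides no $a_i$. If $p$ divides $a_i$, take $\ell=a_i$ and
$\lambda=\varpi_i$. Then $J=\{i\}$, and $h^0=1$ while the Verlinde number is $0$.
\hfill$\square$

\section{Theta functions which do not lift.}

In this section $p$ is a torsion prime, $g\geq1$, and $x$ is the only marked point.
We fix a representation $V$ with $d_V=d$, and an index $i$ such that $p$ does not
divide $d/a_i$. Such an index exists by the definition of $d$, and $p$ divides
$a_i$. We keep the notation of (\ref{vertex}). Our aim is to count the sections of
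$\cL^{md}\otimes\ad_x^*$ on $\Bun_G$.

\para{The construction.}\label{construction}
Let $\xi$ be a general line bundle of degree $g-1$ on $X$. The determinant of
$R\Gamma(X,E(V)\otimes\xi)$ gives a section $s_\xi$ of $\cL^d$. (This section is
defined for every $\xi$ of degree $g-1$.) Its nonvanishing locus $\cU_\xi$ consists
of the $E$ such that $E(V)\otimes\xi$ has no cohomology.

Fix a local coordinate $z$ at $x$ and a trivialization of $\xi$ near $x$. Let $E$ be
a family in $\cU_\xi$ over a $k$-algebra $A$, trivialized modulo $z^2$; such
trivializations exist locally on the base. For each $v\in V\otimes A$ there is a
unique section of $E(V)\otimes\xi(x)$ with polar part $z^{-1}v$. Write its
expansion as
$$z^{-1}v+C(v)+O(z),\qquad C\in\End(V)\otimes A.$$
A change of trivialization multiplies expansions by $h(1+zb)$, with $h\in G(A)$ and
$b\in\g\otimes A$. It replaces $C$ by $h(C+b)h^{-1}$. By (\ref{trace}) we have
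$\tr_V(ab)=0$ for all $a\in\g\otimes A$. So the linear form
$$\tau_\xi:a\longmapsto\tr_V(aC)$$
is a well defined section of $\ad_x^*$ on $\cU_\xi$.

\begin{stmt}{Lemma}\label{lem:extend}
The product $s_\xi\tau_\xi$ extends to a section $\psi_\xi$ of
$\cL^d\otimes\ad_x^*$ on $\Bun_G$.
\end{stmt}

\begin{proof}
As $\Bun_G$ is smooth and $\cU_\xi$ is dense, we may work on a small smooth affine
chart. Put $F=E(V)\otimes\xi$. For large $q$, the cohomology of $F$ is computed by
the map of free modules of equal rank
$$\delta:H^0(F(qx))\longrightarrow H^0(F(qx)/F),$$
and $s_\xi=\det\delta$. Trivialize $E$ modulo $z^{q+1}$. Then $C(v)$ is the constant
term of $\delta^{-1}(z^{-1}v)$. By Cramer's rule $(\det\delta)\,C$ is regular.
\end{proof}

\para{The test bundles.}\label{test}
Choose $N\geq1$ such that $\gamma=N\nu$ lies in $Q^\vee$. By (\ref{eq:nu}), $N$ is a
multiple of $a_i$, hence of $p$. Let $\eta\in\Pic(X)$ have order exactly $N$, and let
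$E_\eta$ be the $G$-bundle induced from $\eta$ by the cocharacter $\gamma$. Thus
$$E_\eta(V)=\bigoplus_\chi V_\chi\otimes\eta^{\pair{\chi}{\gamma}}.$$
Let $\epsilon$ be a rational section of $\eta$ which generates it at $x$. Let $f$ be
the function that corresponds to $\epsilon^N$ under an isomorphism
$\eta^N\simeq\cO_X$. The form $\omega_\eta=df/f$ is regular and independent of the
choices, because $p$ divides $N$. It is not zero, for otherwise $f$ would be a
$p$-th power and $\eta^{N/p}$ would be trivial.

\begin{stmt}{Proposition}\label{prop:value}
If $s_\xi(E_\eta)\neq0$ and $\omega_\eta(x)\neq0$, then $\psi_\xi(E_\eta)\neq0$.
\end{stmt}

\begin{proof}
Trivialize $E_\eta$ near $x$ by $\epsilon$, and put $\kappa=(\omega_\eta/dz)(x)$. If
$\eta^j\otimes\xi$ has no cohomology, let $(z^{-1}+c_j+\cdots)\,\epsilon^j$ be the
normalized section of $\eta^j\otimes\xi(x)$. Multiplying it by the global section
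$f(x)\,\epsilon^N/f$ of $\eta^N$ gives
$$c_{j+N}=c_j-\kappa.$$
The operator $C$ acts on $V_\chi$ by $c_{\pair{\chi}{\gamma}}$. Pick a weight
$\chi_\Sigma$ in each class $\Sigma$ of Lemma \ref{lem:sums}. For $\chi\in\Sigma$ the
number $\pair{\chi-\chi_\Sigma}{\nu}$ is an integer, and
$$c_{\pair{\chi}{\gamma}}=c_{\pair{\chi_\Sigma}{\gamma}}
-\kappa\,\pair{\chi-\chi_\Sigma}{\nu}.$$
So the restriction of $\tau_\xi(E_\eta)$ to $\ft$ is the following element of
$P\otimes k$:
$$\sum_\Sigma c_{\pair{\chi_\Sigma}{\gamma}}\Bigl[\,\sum_{\chi\in\Sigma}n_\chi\,\chi\Bigr]
-\kappa\Bigl[\,\sum_\Sigma\sum_{\chi\in\Sigma}
n_\chi\pair{\chi-\chi_\Sigma}{\nu}\,\chi\Bigr].$$
The brackets are elements of $P$, which we may compute in $P\otimes\Q$. By Lemma
\ref{lem:sums} the first ones are zero and the last is $(d/a_i)\varpi_i$. Hence
$$\tau_\xi(E_\eta)|_\ft=-\kappa\,\frac{d}{a_i}\,\varpi_i,$$
which is nonzero by the choice of $i$.
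\end{proof}

\begin{stmt}{Proposition}\label{prop:vanish}
Let $(\cX,x)$ be a lift of $(X,x)$ to a complete discrete valuation ring $R$ of
characteristic zero. Suppose that $\eta$ lifts to a line bundle $\tilde\eta$ with
$\tilde\eta^N\simeq\cO_\cX$. Then every section of $\cL^\ell\otimes\ad_x^*$ over $R$
vanishes at $E_\eta$.
\end{stmt}

\begin{proof}
The value of the section at $E_{\tilde\eta}$ lies in a free $R$-module, so it is
enough to show that it is zero over an algebraic closure $\bar K$ of the fraction
field. There the bundle is induced from a $\mu_N$-torsor. Hence the centralizer of
$\gamma(\mu_N)$ acts on it by automorphisms. This centralizer contains the
connected semisimple group $H\supset T$ with root system $\Phi'$. The group $H$ has
no nontrivial characters, so it acts trivially on the fiber of $\cL$. It acts on the
fiber of $\ad_x^*$ by the coadjoint representation. The value therefore lies in
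$(\g_{\bar K}^*)^H\subset(\ft_{\bar K}^*)^{W'}=0$.
\end{proof}

\para{Proof of Theorem \ref{th:genus}.}
Put $q=\min(m,(p^g-1)/(p-1))$.

\medskip\noindent{\em Step 1: $X$ ordinary, $x$ general.}
The group $\Pic^0(X)$ is divisible and has $(p^g-1)/(p-1)$ subgroups of order $p$.
Choose $\eta_1,\dots,\eta_q$ of order $N$ such that the $\eta_a^{N/p}$ generate
distinct subgroups. Assume that no $\omega_{\eta_a}$ vanishes at $x$. Write
$E_a=E_{\eta_a}$, and let $S_a$ be the set of line bundles
$\eta_a^{\pair{\chi}{\gamma}}$, with $\chi$ a weight of $V$.

The root $\alpha_i$ is a difference of two weights of $V$. So the cyclic group
generated by $S_a$ contains $\eta_a^{\pair{\alpha_i}{\gamma}}$, whose order is a
multiple of $a_i$ by (\ref{vertex}). It therefore contains $\eta_a^{N/p}$. It follows
that $S_b\not\subset S_a$ for $b\neq a$.

The set of $\xi$ with $s_\xi(E_a)=0$ is the union of the translates of the theta
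divisor of $\Pic^{g-1}(X)$ by the inverses of the elements of $S_a$. Distinct
elements give distinct irreducible divisors. So for $b\neq a$ there is a
$\xi_{ab}$ such that $s_{\xi_{ab}}$ vanishes at $E_b$ and not at $E_a$. With $\xi$
general, put
$$\Psi_a=\psi_\xi\cdot s_\xi^{\,m-q}\cdot\prod_{b\neq a}s_{\xi_{ab}}
\ \in\ H^0(\Bun_G,\cL^{md}\otimes\ad_x^*).$$
By Proposition \ref{prop:value}, $\Psi_a(E_b)\neq0$ if and only if $a=b$.

Lift $(X,x)$ to the Witt vectors. The $N$-torsion of the relative Jacobian is
finite and flat. So over a finite extension $R$ all the $\eta_a$ lift to
$N$-torsion line bundles. By Lemma \ref{lem:spec}, the sections that extend over
$R$ form a subspace of dimension $v_g(md,\theta)$. By Proposition
\ref{prop:vanish} they vanish at every $E_a$. So $\Psi_1,\dots,\Psi_q$ are linearly
independent modulo this subspace, which gives the inequality.

\medskip\noindent{\em Step 2: $X$ ordinary, $x$ arbitrary.}
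Consider the constant curve over $R=\hat\cO_{X,x}$, marked by the tautological
section. The forms $\omega_{\eta_a}$ are defined over $k$, so Step 1 applies to the
geometric generic fiber. Conclude by Lemma \ref{lem:spec} and
(\ref{facts})$(c)$.

\medskip\noindent{\em Step 3: the general case.}
Ordinary curves are dense in the moduli of curves of genus $g$ \cite{Ko}. So
$(X,x)$ is the special fiber of a pointed curve over $k[[t]]$ with ordinary
generic fiber. Conclude in the same way from Step 2. \hfill$\square$

\para{Proof of Theorem \ref{th:main}.}
The case $g=0$, $n\leq2$ is (\ref{birkhoff}). If $g=0$ and $n\geq3$, take $\ell=a_i$
and $\ul\lambda=(\varpi_i,\varpi_i^*,\theta,0,\dots,0)$. If $g\geq1$, take $\ell=d$
and $\ul\lambda=(\theta,0,\dots,0)$. Then $h^0>v_g$ by Theorems \ref{th:line} and
\ref{th:genus}, and so $h^1\neq0$ by Theorem \ref{th:ineq}. \hfill$\square$

\section{Higher cohomology.}

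In this section $p$ is a torsion prime, $g\geq2$, and there are no marked points.
Now $V$ denotes a faithful representation, of Dynkin index $e$. We define $s_\xi$
and $\cU_\xi$ as in (\ref{construction}) using this representation, so that
$s_\xi$ is a section of $\cL^e$.

\para{}\label{cfg}
We use the following theorem \cite[Theorem 1.1]{TK}. {\em If a reductive group
$\Gamma$ acts rationally on a finitely generated commutative $k$-algebra $A$, then
$H^*(\Gamma,A)$ is a finitely generated $k$-algebra.} Apply it to the square-zero
extension $A\oplus A/I$, where $I$ is an invariant ideal. We find that
$H^*(\Gamma,A/I)$ is a finitely generated module over $H^*(\Gamma,A)$.

\begin{stmt}{Lemma}\label{lem:affine}
Let $\cX\to S$ be a family of smooth connected projective curves over an affine
$k$-scheme of finite type, with a finite flat map $\pi:\cX\to\PP^1_S$. Let $\xi$ be
a line bundle of relative degree $g-1$. Then $\cU_\xi\simeq[\Spec A/\GL_M]$ for
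some $M$ and some finitely generated $k$-algebra $A$.
\end{stmt}

\begin{proof}
Consider first the group $\GL(V)$, and put $M=\dim V\cdot\deg\pi$. For a vector
bundle $F$ of rank $\dim V$, the cohomology of $F\otimes\xi$ vanishes if and only if
$\pi_*(F\otimes\xi)$ is isomorphic to $\cO(-1)^M$ on the fibers. A bundle $F$
together with such an isomorphism is the same as a $\pi_*\cO_\cX$-module structure
on $\cO(-1)^M$. Indeed, such a module is flat over the base and torsion free on
the fibers, hence locally free on $\cX$. These structures are the algebra
homomorphisms $\pi_*\cO_\cX\to\mathrm{Mat}_M(\cO_{\PP^1_S})$. They form an affine
scheme of finite type, on which $\GL_M$ acts by changing the isomorphism.

Reductions of $F$ to $G$ are the sections of a bundle with affine fiber
$\GL(V)/G$ over a projective curve. So $\Bun_G\to\Bun_{\GL(V)}$ is affine and of
finite type, and the lemma follows.
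\end{proof}

\para{}
Take $\nu,\nu'$ as in Lemma \ref{lem:pair}, and $N$ such that $N\nu$ and $N\nu'$ lie
in $Q^\vee$. For line bundles $\eta,\eta'$, let $E_{\eta,\eta'}$ be the $G$-bundle
induced by the homomorphism $(N\nu,N\nu'):\mathbb G_m^2\to T$.

\begin{stmt}{Proposition}\label{prop:wild}
Suppose that $\eta,\eta'$ generate a subgroup $(\Z/N\Z)^2$ of $\Pic(X)$, and that
$E=E_{\eta,\eta'}$ lies in $\cU_\xi$. Then $E$ is a closed point of $\cU_\xi$, and
$H^j(\Aut E,k)\neq0$ for infinitely many $j$.
\end{stmt}

\begin{proof}
The bundle $E$ is induced from a torsor $Y\to X$ under the linearly reductive
group scheme $\Delta=\mu_N^2$. We have
$$H^0(Y,\cO_Y)=\bigoplus_{a,b\in\Z/N\Z}H^0(X,\eta^a\otimes\eta'^{\,b})=k.$$
So for an affine $\Delta$-scheme $Z$, the scheme of sections of $Y\times^\Delta Z$
is the fixed point scheme $Z^\Delta$.

In particular $\Aut E=G^\Delta$. This group is smooth. Its Lie algebra is $\ft$,
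because no root is trivial on $\Delta$. It is therefore an extension by $T$ of the
group $\Pi$ of elements of $W$ that fix $\nu$ and $\nu'$ modulo $Q^\vee$. Hence
$H^*(\Aut E,k)=H^*(\Pi,k)$. By Lemma \ref{lem:pair}, $p$ divides the order of $\Pi$,
so this cohomology is nonzero in infinitely many degrees \cite{Sw}.

The stack $\cU_\xi$ maps to the stack of semistable vector bundles of degree zero.
The polystable bundle $E(V)$ is a closed point of the latter. The inverse image of
this point is $[(\GL(V)/G)^\Delta/\GL(V)^\Delta]$. For a $k$-point $y$ of
$(\GL(V)/G)^\Delta$, the map $\GL(V)\to\GL(V)/G$, $h\mapsto hy$, is smooth and
$\Delta$-equivariant. It remains smooth on the fixed point schemes, as $\Delta$ is
linearly reductive. So all orbits of $\GL(V)^\Delta$ in $(\GL(V)/G)^\Delta$ are
open, and therefore closed. Thus $E$ is a closed point.
\end{proof}

\para{Proof of Theorem \ref{th:high}.}
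The curve $X$ may have no line bundles of order $p$, so we work in a family.

\medskip\noindent{\em Step 1: the family.}
By \cite{Ko} there is a family $\cX\to S$ over a smooth connected affine curve, with
fiber $X$ at a point $0$ and with ordinary generic fiber. As $g\geq2$, the Picard
group of the geometric generic fiber contains $(\Z/N\Z)^2$. After a finite base
change, two generators extend to line bundles $\eta,\eta'$ on $\cX$. Replacing $S$
by an \'etale neighborhood of a point above $0$, we can arrange the following.
\begin{itemize}
\item The point $0$ is the zero scheme of a function $t$ on $S$.
\item On every other closed fiber, $\eta$ and $\eta'$ generate $(\Z/N\Z)^2$.
\item There is a finite flat map $\cX\to\PP^1_S$.
\item There is a line bundle $\xi$ of relative degree $g-1$ such that
$E_{\eta,\eta'}$ defines a section $\sigma:S\to\cU_\xi$.
\end{itemize}
For the last point, extend a general line bundle of degree $g-1$ from $X$. This
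works because $E_{\eta,\eta'}(V)$ is a sum of line bundles of degree zero.

Write $\cU_\xi=[\Spec A/\GL_M]$ as in Lemma \ref{lem:affine}. The algebra $A$ is flat
over $S$. Let $\cU_0=[\Spec(A/t)/\GL_M]\subset\Bun_G(X)$ be the fiber at $0$.

\medskip\noindent{\em Step 2: $H^j(\cU_0,\cO)\neq0$ for infinitely many $j$.}
Suppose instead that $H^j(\GL_M,A/t)=0$ for all $j\geq j_0$. Put
$H^*=H^*(\GL_M,A)$. The long exact sequence gives $tH^j=H^j$ for $j\geq j_0$. By
(\ref{cfg}), each $H^j$ is a finitely generated $H^0$-module, and the ideal
$H^{\geq j_0}$ is generated in finitely many degrees. Nakayama's lemma gives an
element $a\in1+tH^0$ which annihilates this ideal.

The invariant function $a$ equals $1$ at $\sigma(0)$. So it is nonzero at
$E=\sigma(s)$ for some closed point $s\neq0$. By Proposition \ref{prop:wild}, $E$
corresponds to a closed orbit $\Spec(A/I)\simeq\GL_M/\Aut E$. By (\ref{cfg}),
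$$H^*(\Aut E,k)=H^*(\GL_M,A/I)$$
is a finitely generated $H^*$-module. The element $a$ acts on it by a nonzero
scalar, so $H^{\geq j_0}$ acts by zero. The module therefore vanishes in large
degrees. This contradicts Proposition \ref{prop:wild}.

\medskip\noindent{\em Step 3: from $\cU_0$ to $\Bun_G$.}
Fix $j$ with $H^j(\cU_0,\cO)\neq0$. By (\ref{facts})$(c)$ there is a quasi-compact
open substack $\cV\supset\cU_0$ of $\Bun_G(X)$ whose complement has codimension at
least $j+2$. Then $H^j(\Bun_G,\cL^{me})=H^j(\cV,\cL^{me})$ for all $m$. Since $\cU_0$
is the nonvanishing locus of $s_\xi$ in $\cV$,
$$H^j(\cU_0,\cO)=\varinjlim_mH^j(\cV,\cL^{me}),$$
the transition maps being multiplication by $s_\xi$. The limit is nonzero, so its
terms are nonzero for all sufficiently large $m$. \hfill$\square$

\end{document}
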